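\documentclass[11pt, a4paper]{amsart}
\usepackage[a4paper, margin=3cm]{geometry}
\usepackage{amssymb,amsfonts}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\Z{\mathbb Z}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\vt}{\mathbin{\bar{\otimes}}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\III}{\mathrm{III}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}
\title[Factor representations which detect nuclearity]{On the types of factor representations which detect nuclearity}
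\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we determine which types of factor representations must be examined in order to decide whether a separable C*-algebra is nuclear. We show that each of the types II$_1$, II$_\infty$ and III$_\lambda$, for $\lambda\in(0,1]$, is needed, and that type III$_0$ is not. In particular, the analogue of Glimm's theorem for nuclearity is false: there is a simple separable unital non-nuclear C*-algebra all of whose semifinite representations generate injective von Neumann algebras.

The main step is the computation of a bidual. If $A$ is a weakly dense exact C*-subalgebra of $M$ which has a weak expectation and the Akemann--Ostrand property, then for every unital nuclear $D$ the bidual of $A\otimes D$ is the direct sum of $M\vt D^{**}$ and an injective algebra. As another application, we obtain a form of Ozawa's solidity theorem for subalgebras without conditional expectation.
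\end{abstract}
\maketitle

\section{Introduction}
A representation $\pi$ of a C*-algebra $B$ is called a factor representation if $\pi(B)''$ is a factor, and it is a classical problem to describe the factors which arise in this way from a given $B$. Two theorems govern the separable case. Glimm~\cite{Gl} proved that $B$ is of type I as soon as it has no factor representation of type II, and also as soon as it has none of type III. By the work of Connes~\cite{Co76} and of Choi and Effros~\cite{CE}, $B$ is nuclear if and only if all of its factor representations generate injective factors.

Mar\'echal~\cite{Ma} sharpened Glimm's theorem by showing that a separable C*-algebra which is not of type I generates every infinite hyperfinite factor. Thus the failure of the type I property is visible in each of the types II$_\infty$ and III$_\lambda$. This raises the corresponding problem for nuclearity: \emph{must a separable non-nuclear C*-algebra generate a non-injective factor of type II? Must it generate one of type III?} To our knowledge both questions were open, although we cannot point to a printed statement of them. There is some evidence for a positive answer. Injectivity of a type III factor is decided by its semifinite core, and it was recently shown that nuclearity is detected by the tensor product with the single II$_1$ factor $L(\mathbb F_2)$ (see \cite[Theorem 3.1]{X}). A negative answer, on the other hand, requires control of \emph{all} the representations of a given type of an algebra which is not of type I.

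In this paper we answer both questions in the negative, and we solve the problem for arbitrary sets of types. Namely, a set of types detects the nuclearity of separable C*-algebras if and only if it contains II$_1$, II$_\infty$ and III$_\lambda$ for every $\lambda\in(0,1]$ (Theorem~\ref{thm:test}). In fact, for each of these types we find a simple separable exact C*-algebra which has exactly one non-injective factor representation up to quasi-equivalence, and this representation has the given type.

In Section~\ref{sec:equi}, we show that a weak expectation places the standard form of a bidual inside an ultrapower, compatibly with the modular conjugations. This is close to the results of Haagerup, Pisier (see \cite[Chapters 22 and 23]{Pi}) and Bannon, Marrakchi and Ozawa~\cite{BMO}, which relate conditional expectations to weak containment of bimodules.

In Section~\ref{sec:bidual}, we combine this embedding with the property discovered by Akemann and Ostrand~\cite{AO} for free groups. Ozawa~\cite{Oz04} used that property, together with local reflexivity, to prove the injectivity of relative commutants in one fixed representation. We use the last step of his argument, and we prove injectivity in every representation which is disjoint from the fixed one.

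In Section~\ref{sec:types}, we attach to a separable C*-algebra the set of types of its non-injective factor representations. We prove that if this set contains III$_0$ then it contains II$_\infty$. We also show that solidity is unavoidable for algebras with few non-injective representations.

Finally, in Section~\ref{sec:examples}, we turn to examples, mainly the free Araki--Woods C*-algebras of Shlyakhtenko~\cite{Sh}. They yield the results announced above, and they show that a countable set of types is subject to no other restriction than the one found in Section~\ref{sec:types}.

\emph{Throughout, representations are nondegenerate, and $\odot$, $\otimes$ and $\vt$ denote the algebraic, minimal and von Neumann algebra tensor products. A representation is said to be injective, or of a given type, when the von Neumann algebra it generates is so. We use freely the following permanence properties (see \cite[Section 6]{Co76} and \cite[Chapter XV]{Ta}). Injectivity passes to commutants, to ranges of conditional expectations, and to the algebra generated by an injective algebra and a continuous unitary representation of an amenable group which normalizes it. A direct integral is injective if and only if almost every fiber is.}

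\section{Equimodular embeddings of biduals}\label{sec:equi}

In this section we compare the standard form of a bidual with that of a single representation.

Every von Neumann algebra $P$ has a standard form, with Hilbert space $\CH_P$ and modular conjugation $J_P$. It is unique up to unitary equivalence, and it is realized by the GNS construction $x\mapsto x_\phi$ of any faithful normal semifinite weight $\phi$. If $s\in P$ is a projection, the standard form of $sPs$ is obtained by restriction to $sJ_PsJ_P\CH_P$ (see \cite{Ha75}).

\begin{Definition}
A normal unital $*$-homomorphism $\theta:N\to P$ will be called \emph{equimodular} if there is an isometry $u:\CH_N\to\CH_P$ such that
\[
uJ_N=J_Pu \qquad\text{and}\qquad ux=\theta(x)u,\quad x\in N.
\]
\end{Definition}

The term is adapted from \cite{BISS}, where it is used for state-preserving endomorphisms. The next lemma is a consequence of Takesaki's theorem on conditional expectations. For weight-preserving endomorphisms it is contained in \cite[Theorem 3.4]{BM}; here we must allow expectations which are not faithful.

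\begin{Lemma}\label{lem:equi}
Let $\theta:N\to P$ be a normal unital $*$-homomorphism. Suppose that there is a normal contraction $R:P\to N$ with $R\circ\theta=\id$. Then $\theta$ is equimodular.
\end{Lemma}
\begin{proof}
The map $E=\theta\circ R$ is a normal projection of norm one onto $\theta(N)$, so it is a conditional expectation by Tomiyama's theorem. Let $s$ be its support, i.e.\ the smallest projection with $E(s)=1$. For every unitary $v\in\theta(N)$ we have $E(vsv^*)=1$, hence $s\le vsv^*$. Therefore $s$ commutes with $\theta(N)$. Since $R(s\theta(x))=x$, the map $x\mapsto s\theta(x)$ identifies $N$ with a unital subalgebra of $sPs$. Under this identification $R|_{sPs}$ is a faithful normal conditional expectation onto $N$.

Choose a faithful normal semifinite weight $\psi$ on $N$, and let $\phi=\psi\circ R|_{sPs}$. By Takesaki's theorem (see \cite[Theorem IX.4.2]{Ta} and its proof), the isometry $u:x_\psi\mapsto (s\theta(x))_\phi$ intertwines the modular conjugations of $\psi$ and $\phi$. It clearly satisfies $ux=s\theta(x)u$. It remains to identify the GNS space of $\phi$ with $sJ_PsJ_P\CH_P$. This subspace is invariant under $J_P$ and $\theta(N)$, and $s$ acts on it as the identity.
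\end{proof}

We will need two facts about ultrapowers. The first is a theorem of Raynaud~\cite{Ra} (see also \cite[Section 3]{AH}). Given an ultrafilter $\CU$, let $P_\CU$ be the von Neumann algebra on the Hilbert space ultrapower $(\CH_P)_\CU$ generated by the operators $(x_i)_\CU$, where $(x_i)$ is a bounded family in $P$. Then $P_\CU$ is in standard form with modular conjugation $(J_P)_\CU$. Its predual is the Banach space ultrapower $(P_*)_\CU$, with the pairing $\lim_\CU\omega_i(x_i)$.

The second is the principle of local reflexivity for Banach spaces, in the form given in \cite[Proposition 6.7]{He}. For every Banach space $X$ there are an ultrafilter $\CU$ and a linear isometry $L:X^{**}\to X_\CU$ such that, whenever $L\omega=(\omega_i)_\CU$, the weak$^*$ limit of $(\omega_i)$ along $\CU$ is $\omega$.

\begin{Definition}
Let $C$ be a unital C*-subalgebra of a von Neumann algebra $P$. A \emph{weak expectation} for $C\subseteq P$ is a unital completely positive map $\Theta:P\to C^{**}$ such that $\Theta(c)=c$ for all $c\in C$.
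\end{Definition}

\begin{Theorem}\label{thm:embed}
Suppose that $C\subseteq P$ has a weak expectation. Then there is an ultrafilter $\CU$ such that the normal extension $\iota:C^{**}\to P_\CU$ of the map $c\mapsto(c)_\CU$ is equimodular.
\end{Theorem}
\begin{proof}
Let $\Theta$ be a weak expectation, and choose $\CU$ and $L:P^*\to(P_*)_\CU$ as above for $X=P_*$. Regarding the elements of $C^*$ as normal functionals on $C^{**}$, we define a contraction
\[
S:C^*\to (P_\CU)_*,\qquad S\omega=L(\omega\circ\Theta).
\]
Its adjoint $R:P_\CU\to C^{**}$ is a normal contraction. Let $c\in C$ and $\omega\in C^*$, and write $S\omega=(\omega_i)_\CU$. Then
\[
\omega(R(\iota(c)))=\lim_\CU\omega_i(c)=\omega(\Theta(c))=\omega(c).
\]
Hence $R\circ\iota$ is the identity on $C$, and by normality on $C^{**}$. Now Lemma~\ref{lem:equi} applies.
\end{proof}

\begin{Lemma}\label{lem:tensor}
Suppose that $A\subseteq M$ has a weak expectation, and let $D$ be a unital nuclear C*-algebra. Then $A\otimes D\subseteq M\vt D^{**}$ has a weak expectation.
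\end{Lemma}
\begin{proof}
Let $\Theta:M\to A^{**}$ be a weak expectation. Choose unital completely positive maps $\alpha_i:D\to M_{n_i}(\C)$ and $\beta_i:M_{n_i}(\C)\to D$ with $\beta_i\alpha_i\to\id$ pointwise in norm. Since $A^{**}\otimes M_n(\C)=(A\otimes M_n(\C))^{**}$, the formula
\[
\Theta_i=(\id_A\otimes\beta_i)^{**}\circ(\Theta\otimes\id)\circ(\id_M\vt\alpha_i^{**})
\]
defines unital completely positive maps from $M\vt D^{**}$ to $(A\otimes D)^{**}$. They satisfy $\Theta_i(a\otimes d)=a\otimes\beta_i\alpha_i(d)$, so any pointwise weak$^*$ cluster point of $(\Theta_i)$ is a weak expectation.
\end{proof}

\section{Biduals and the Akemann--Ostrand property}\label{sec:bidual}

We now describe a class of C*-algebras whose biduals can be computed up to an injective summand.

\begin{Definition}\label{def:adm}
Let $M$ be a von Neumann algebra in standard form on $\CH$, with modular conjugation $J$, and let $A\subseteq M$ be a weakly dense unital C*-subalgebra. We will say that the pair $(A,M)$ is \emph{admissible} if
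\begin{enumerate}
\item $A$ is exact;
\item $A\subseteq M$ has a weak expectation;
\item the $*$-homomorphism $A\odot JAJ\to\CB(\CH)/\CK(\CH)$ given by multiplication is continuous for the minimal tensor norm.
\end{enumerate}
\end{Definition}

Condition (3) is the Akemann--Ostrand property. Exactness will be used only through Kirchberg's theorem that exact C*-algebras are locally reflexive. That is, if $C$ is exact, then for every C*-algebra $F$ the canonical map $C^{**}\odot F\to(C\otimes F)^{**}$ is continuous for the minimal norm (see \cite[Sections 9.2 and 9.3]{BO}).

\begin{Theorem}\label{thm:bidual}
Let $(A,M)$ be an admissible pair, and let $D$ be a unital nuclear C*-algebra. Let $z$ be the central projection of $(A\otimes D)^{**}$ which supports the canonical normal surjection onto $M\vt D^{**}$. Then $N_0=(1-z)(A\otimes D)^{**}$ is injective. In other words,
\[
(A\otimes D)^{**}\cong (M\vt D^{**})\oplus N_0,\qquad\text{with $N_0$ injective.}
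\]
\end{Theorem}
\begin{proof}
Let $C=A\otimes D$, $N=C^{**}$ and $P=M\vt D^{**}$. If $D^{**}$ is in standard form on $\CH_1$ with modular conjugation $J_1$, then $\CH_P=\CH\otimes\CH_1$ and $J_P=J\otimes J_1$. We write
\[
C^\circ=J_PCJ_P=JAJ\otimes J_1DJ_1 .
\]
By Lemma~\ref{lem:tensor} and Theorem~\ref{thm:embed}, there are an ultrafilter $\CU$ and an isometry $u$ from $\CH_N$ into $\widetilde\CH=(\CH\otimes\CH_1)_\CU$ such that
\begin{equation}\label{eq:intertwine}
ux=\iota(x)u,\qquad uJ_NcJ_N=(J_PcJ_P)_\CU\,u,\qquad x\in N,\ c\in C.
\end{equation}

The algebras $\CB(\CH)$ and $\CB(\CH_1)$ act on $\widetilde\CH$ by constant families, and the two actions commute. Let $p$ be the projection onto the closed span of $\CK(\CH)\widetilde\CH$. It commutes with both actions. The representation of $\CK(\CH)$ on $p\widetilde\CH$ is nondegenerate, so we may write $p\widetilde\CH=\CH\otimes\mathcal L$, where $x\in\CB(\CH)$ acts as $x\otimes1$. Then $D$ acts as $1\otimes\sigma$ for some representation $\sigma$. It follows that the representation of $C$ on $p\widetilde\CH$ extends normally to $M\vt D^{**}$, which means that $\iota(1-z)p=0$. By \eqref{eq:intertwine}, the subspace $\CH_0=(1-z)\CH_N$ therefore satisfies
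\begin{equation}\label{eq:singular}
u\CH_0\subseteq(1-p)\widetilde\CH .
\end{equation}

On $(1-p)\widetilde\CH$ the action of $\CB(\CH)$ factors through the Calkin algebra. Thus condition (3) yields a representation of $A\otimes JAJ$ on this space. The algebras $D$ and $J_1DJ_1$ are nuclear, and they commute with this representation and with each other. Hence the action of $C\odot C^\circ$ on $(1-p)\widetilde\CH$ is continuous for the minimal norm. Note that $\CH_0$ carries the standard form of $N_0$. By \eqref{eq:intertwine} and \eqref{eq:singular}, we obtain a $*$-homomorphism
\[
\mu:C\otimes C^\circ\to\CB(\CH_0),\qquad \mu(c\otimes J_Pc'J_P)=cJ_Nc'J_N|_{\CH_0}.
\]

We conclude as in \cite{Oz04}. Extend $\mu$ normally to $(C\otimes C^\circ)^{**}$. Since $C$ is exact, this gives a $*$-homomorphism on $C^{**}\otimes C^\circ$ which is normal in the first variable. Its restriction to $N_0\otimes C^\circ$ is unital, and it sends $x\otimes y$ to $x\mu(1\otimes y)$. By Arveson's theorem this restriction extends to a unital completely positive map
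\[
\Psi:\CB(\CH_0)\otimes C^\circ\to\CB(\CH_0).
\]
The algebra $1\otimes C^\circ$ lies in the multiplicative domain of $\Psi$. Consequently $\Psi(T\otimes1)$ belongs to $\mu(1\otimes C^\circ)'=N_0$ for every $T\in\CB(\CH_0)$. Thus $T\mapsto\Psi(T\otimes1)$ is a conditional expectation of $\CB(\CH_0)$ onto $N_0$, and $N_0$ is injective.
\end{proof}

Quasi-equivalence classes of representations correspond to central projections of the bidual. Hence the case $D=\C$ reads as follows.

\begin{Corollary}\label{cor:unique}
Let $(A,M)$ be an admissible pair. Then every representation of $A$ which is disjoint from the inclusion $A\subseteq M$ is injective. If $M$ is a non-injective factor, then the inclusion is the only non-injective factor representation of $A$, up to quasi-equivalence.
\end{Corollary}

\begin{Remark}
Ozawa's theorem requires no weak expectation, but in Theorem~\ref{thm:bidual} it cannot be omitted. Indeed, by \cite{Bl} the CAR algebra has a non-nuclear unital subalgebra $A$, and $A$ is exact. Its weak closure $M$ in the hyperfinite II$_1$ factor is semidiscrete, so condition (3) holds. However $M$ is injective and $A^{**}$ is not.
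\end{Remark}

The freedom to choose $D$ gives information on subalgebras of $M$. We stress that in the next statement $Q$ need not be the range of a normal conditional expectation.

\begin{Corollary}\label{cor:split}
Let $(A,M)$ be an admissible pair such that $M_*$ is separable, and let $Q\subseteq M$ be an injective von Neumann subalgebra. Then there is a central projection $e$ of $Q'\cap M$ with the following properties:
\begin{enumerate}
\item the map $y\otimes x\mapsto yxe$ extends to a normal representation of $M'\vt Q$ on $e\CH$;
\item $(1-e)(Q'\cap M)$ is injective.
\end{enumerate}
\end{Corollary}
\begin{proof}
The pair $(JAJ,M')$ is also admissible. Since $Q$ is approximately finite dimensional (see \cite[Chapter XVI]{Ta}), it contains a weakly dense unital AF algebra $D$. Multiplication defines a representation of $JAJ\otimes D$ on $\CH$ which generates $(Q'\cap M)'$. Let $e$ be the image of the projection $z$ of Theorem~\ref{thm:bidual} under this representation. Then (1) holds by the definition of $z$, and (2) follows by passing to the commutant.
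\end{proof}

\section{The types of a non-nuclear C*-algebra}\label{sec:types}

In this section $B$ is an arbitrary separable C*-algebra. Every factor representation of $B$ is quasi-equivalent to a cyclic one, so we only consider separable Hilbert spaces.

\begin{Definition}
Let $\CT=\{\II_1,\II_\infty\}\cup\{\III_\lambda:0\le\lambda\le1\}$. We denote by $\Sigma(B)\subseteq\CT$ the set of types of the non-injective factor representations of $B$. We will say that a set $\Sigma\subseteq\CT$ \emph{detects nuclearity} if a separable C*-algebra is nuclear whenever all of its factor representations with type in $\Sigma$ are injective.
\end{Definition}

By \cite{CE,Co76}, $B$ is nuclear if and only if $\Sigma(B)=\varnothing$. Thus $\Sigma$ detects nuclearity exactly when it meets every nonempty set of the form $\Sigma(B)$.

We will produce new representations by disintegration. Let $\pi$ be a representation of $B$, let $Z\subseteq\pi(B)'$ be an abelian von Neumann algebra, and let $\pi=\int^\oplus\pi_x\,dm(x)$ be the decomposition with diagonal algebra $Z$. Recall (see \cite[Chapter 8]{Di}) that
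\begin{equation}\label{eq:disint}
Z'\cap\pi(B)'=\int^\oplus\pi_x(B)'\,dm(x).
\end{equation}
If $Z$ is the center of this algebra, then almost every $\pi_x$ is a factor representation.

\begin{Proposition}\label{prop:III0}
If $\III_0\in\Sigma(B)$, then $\II_\infty\in\Sigma(B)$.
\end{Proposition}
\begin{proof}
Let $\pi$ be a non-injective factor representation of type III$_0$. Then $P=\pi(B)'$ is also a non-injective factor of type III$_0$. By Connes' discrete decomposition \cite{Co73}, we have $P=P_0\rtimes\Z$, where $P_0$ is of type II$_\infty$ and $\Z$ acts freely on the center $Z$ of $P_0$. By freeness $Z'\cap P=P_0$, and since $\Z$ is amenable, $P_0$ is not injective.

Now decompose $\pi$ over $Z$. By \eqref{eq:disint}, almost every $\pi_x$ is a factor representation of type II, and the set of $x$ for which $\pi_x$ is non-injective is not null. If $e\in Z$ is a nonzero projection, then $P_0'e$ contains the type III factor $\pi(B)''e$, so it is not finite. Hence $P_0'=\int^\oplus\pi_x(B)''\,dm(x)$ is properly infinite, and almost every $\pi_x$ is of type II$_\infty$.
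\end{proof}

The next result is not needed for Theorem~\ref{thm:test}, but it explains where examples are to be found. Let us call a factor \emph{solid} if every diffuse abelian subalgebra which is the range of a faithful normal conditional expectation has an injective relative commutant (compare with \cite{Oz04}).

\begin{Proposition}\label{prop:solid}
Suppose that $B$ has only countably many non-injective factor representations up to quasi-equivalence. Then each of them generates a solid factor.
\end{Proposition}
\begin{proof}
Let $\pi$ be one of them. We may assume that $\pi(B)''$ is in standard form, so it suffices to show that $P=\pi(B)'$ is solid. Let $Q\subseteq P$ be diffuse and abelian, with a faithful normal conditional expectation, and let $Z$ be the center of $Q'\cap P$. Then $Z\supseteq Q$ is diffuse and $Z'\cap P=Q'\cap P$. Moreover $Z$ is invariant under every modular group which preserves $Q$. By Takesaki's theorem there is a normal conditional expectation of $P$ onto $Z$.

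Assume that $Q'\cap P$ is not injective, and decompose $\pi$ over $Z$. By \eqref{eq:disint} and the hypothesis, there is a measurable non-null set $Y$ on which the amplifications $\pi_x\otimes1_{\ell^2}$ are unitarily equivalent to a single representation $\sigma$. Let $e\in Z$ be the projection corresponding to $Y$. The integral of these amplifications over $Y$ is equivalent to $\sigma\otimes1_{L^2(Y)}$, with $Ze$ acting as $L^\infty(Y)$ (see \cite[Section 8.1]{Di}). Thus
\[
Ze=L^\infty(Y)\subseteq\CB(L^2(Y))\subseteq ePe\vt\CB(\ell^2).
\]
We obtain a normal conditional expectation of $\CB(L^2(Y))$ onto the diffuse algebra $L^\infty(Y)$, which is impossible.
\end{proof}

\section{Examples}\label{sec:examples}

In this section we compute $\Sigma(B)$ for free Araki--Woods C*-algebras, for reduced C*-algebras of hyperbolic groups, and for a crossed product by the circle. We then deduce our main results.

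\subsection{Free Araki--Woods C*-algebras}
Let $K$ be a complex Hilbert space with $2\le\dim K<\infty$, and let $K_\R$ be a real subspace such that $K$ is the algebraic direct sum of $K_\R$ and $iK_\R$. Let $j\delta^{1/2}$ be the polar decomposition of the map $f+ig\mapsto f-ig$, where $f,g\in K_\R$. We denote by $\ell(f)$ and $r(f)$ the left and right creation operators on the full Fock space $\CF=\C\Omega\oplus\bigoplus_{n\ge1}K^{\otimes n}$. Put
\[
s(f)=\ell(f)+\ell(f)^*,\qquad A=C^*(1,s(f):f\in K_\R),\qquad M=A''.
\]

We recall the following results of Shlyakhtenko~\cite{Sh} (see also \cite{Va}). The vector $\Omega$ is cyclic and separating for $M$, and the associated modular data are given by
\[
J(f_1\otimes\cdots\otimes f_n)=jf_n\otimes\cdots\otimes jf_1,\qquad \sigma_t(s(f))=s(\delta^{it}f).
\]
Furthermore, $M$ is a non-injective factor. It is of type II$_1$ if $\delta=1$, of type III$_\lambda$ if the eigenvalues of $\delta$ generate the group $\lambda^\Z$ with $0<\lambda<1$, and of type III$_1$ otherwise.

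The ingredients of the next proof are known. The argument for the weak expectation goes back to Haagerup~\cite{Ha79}, and the radial multipliers on $M$ were studied by Houdayer and Ricard~\cite{HR}. We include the details, which are short when $K$ is finite dimensional.

\begin{Lemma}\label{lem:AW}
The pair $(A,M)$ is admissible.
\end{Lemma}
\begin{proof}
Let $\mathcal E_\ell$ and $\mathcal E_r$ be the Cuntz--Toeplitz algebras generated by the left and right creation operators. They are nuclear, and they contain $A$ and $JAJ$, respectively. In particular $A$ is exact. Since $[\ell(f),r(g)]=0$ and $[\ell(f)^*,r(g)]$ has rank at most one, $\mathcal E_\ell$ and $\mathcal E_r$ commute modulo the compact operators. By nuclearity, multiplication defines a $*$-homomorphism from $\mathcal E_\ell\otimes\mathcal E_r$ into the Calkin algebra. This proves conditions (1) and (3) of Definition~\ref{def:adm}.

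We now construct a weak expectation. Let $W$ be the complex linear map on the algebraic Fock space such that $W(\Omega)=1$ and
\[
W(f_1\otimes\cdots\otimes f_n)=\sum_{k=0}^n\ell(f_1)\cdots\ell(f_k)\ell(f_{k+1})^*\cdots\ell(f_n)^*,\qquad f_1,\dots,f_n\in K_\R .
\]
Then $W(\xi)\Omega=\xi$. We also have the recursion
\[
s(f)W(f_1\otimes\cdots\otimes f_n)=W(f\otimes f_1\otimes\cdots\otimes f_n)+\ell(f)^*\ell(f_1)\,W(f_2\otimes\cdots\otimes f_n),
\]
in which $\ell(f)^*\ell(f_1)$ is a scalar. It shows that the range of $W$ is the unital $*$-algebra $\mathcal A$ generated by the operators $s(f)$.

Given $y:K^{\otimes l}\to K^{\otimes k}$, let $[y]$ be the operator on $\CF$ which equals $y\otimes1$ on $K^{\otimes(l+m)}$ for $m\ge0$ and vanishes in degrees below $l$. Note that $\|[y]\|=\|y\|$. For $x\in M$, let $\xi_n$ be the component of $x\Omega$ in $K^{\otimes n}$. We claim that
\begin{equation}\label{eq:haagerup}
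\|W(\xi_n)\|\le2(n+1)\|x\|,\qquad x\in M,\ n\geq 0.
\end{equation}
By Kaplansky's density theorem we may assume that $x\in\mathcal A$. Then $x=\sum_nW(\xi_n)$, and $W(\xi_n)=\sum_{k+l=n}[y_{k,l}]$ for suitable $y_{k,l}:K^{\otimes l}\to K^{\otimes k}$. The matrix entry of $x$ from $K^{\otimes l}$ to $K^{\otimes k}$ is
\[
x_{k,l}=\sum_{m=0}^{\min(k,l)}y_{k-m,l-m}\otimes1_{K^{\otimes m}} .
\]
Hence $y_{k,l}=x_{k,l}-x_{k-1,l-1}\otimes1_K$, where the last term is absent if $kl=0$. Thus $\|y_{k,l}\|\le2\|x\|$, which proves \eqref{eq:haagerup}.

Let $(e_i)$ be an orthonormal basis of $K$, and let $\rho(x)=\sum_ir(e_i)xr(e_i)^*$. For $0<t<1$, let $G_t$ be the operator which equals $t^n$ on $K^{\otimes n}$, and define
\[
\Phi_t(x)=G_txG_t+(1-t^2)\sum_{q\ge1}\rho^q(G_txG_t),\qquad x\in\CB(\CF).
\]
On $K^{\otimes(l+m)}$, the operator $\rho^q(G_t[y]G_t)$ equals $t^{k+l+2(m-q)}y\otimes1$ if $q\le m$, and it vanishes if $q>m$. Since $t^{2m}+(1-t^2)\sum_{q=1}^mt^{2(m-q)}=1$, we find that
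\[
\Phi_t([y])=t^{k+l}[y].
\]
In particular $\Phi_t(1)=1$, so the series converges strongly and $\Phi_t$ is a normal unital completely positive map. Moreover $\Phi_t(W(\xi))=t^nW(\xi)$ for $\xi\in K^{\otimes n}$. It follows that $\Phi_t(M)\subseteq M$, and that $\|\Phi_t(a)-a\|\to0$ as $t\to1$ for every $a\in A$.

Finally, let $x\in M$. By \eqref{eq:haagerup} the series $\sum_nt^nW(\xi_n)$ converges in norm to an element of $A$. Both this element and $\Phi_t(x)$ send the separating vector $\Omega$ to $G_tx\Omega$, so they are equal. Therefore $\Phi_t(M)\subseteq A$. Any pointwise weak$^*$ cluster point of the maps $\Phi_t:M\to A^{**}$, as $t\to1$, is a weak expectation.
\end{proof}

For $0<\lambda<1$, let $L_\lambda=\{(w,\sqrt\lambda\,\bar w):w\in\C\}\subseteq\C^2$. The corresponding operator $\delta$ has eigenvalues $\lambda$ and $\lambda^{-1}$. We denote by $A_{\mathrm{tr}}$, $A_\lambda$ and $A_1$ the algebras obtained from the orthogonal sums
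\[
K_\R=\R\oplus\R,\qquad K_\R=\R\oplus\R\oplus L_\lambda,\qquad K_\R=\R\oplus\R\oplus L_{1/2}\oplus L_{1/3},
\]
respectively.

\begin{Theorem}\label{thm:single}
The C*-algebras $A_{\mathrm{tr}}$, $A_{\mathrm{tr}}\otimes\CK(\ell^2)$ and $A_\lambda$, for $\lambda\in(0,1]$, are separable, simple and exact. Each of them has exactly one non-injective factor representation up to quasi-equivalence. Its type is II$_1$, II$_\infty$ and III$_\lambda$, respectively.
\end{Theorem}
\begin{proof}
For $A_{\mathrm{tr}}$ and $A_\lambda$, everything except simplicity follows from Lemma~\ref{lem:AW}, Corollary~\ref{cor:unique} and the results of \cite{Sh} recalled above.

For simplicity we use Avitzour's theorem~\cite{Av}: a reduced free product $(B_1,\phi_1)*(B_2,\phi_2)$ with respect to faithful states is simple if there are unitaries $a$ in the centralizer of $\phi_1$ and $b,c$ in the centralizer of $\phi_2$ with $\phi_1(a)=\phi_2(b)=\phi_2(c)=\phi_2(b^*c)=0$. Let $f_1,f_2$ be unit vectors in the first two summands of $K_\R$. With respect to the vacuum state, $A$ is the reduced free product of $C^*(1,s(f_1))$ and the algebra generated by the remaining summands. Each $s(f_i)$ is fixed by the modular group and has a semicircular distribution. Hence some continuous function of $s(f_i)$ is a Haar unitary $v_i$ in the centralizer. We may take $a=v_1$, $b=v_2$ and $c=v_2^2$.

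Finally, the representations of $A_{\mathrm{tr}}\otimes\CK(\ell^2)$ are those of the form $\pi\otimes\id$, and such a representation generates $\pi(A_{\mathrm{tr}})''\vt\CB(\ell^2)$.
\end{proof}

\begin{Remark}
This answers the two questions in the introduction. The algebra $A_\lambda$ is not nuclear, but by Corollary~\ref{cor:unique} all of its semifinite representations are injective. Similarly, $A_{\mathrm{tr}}$ is not nuclear, but all of its properly infinite representations are injective. Neither statement is vacuous, since by Glimm's theorem both algebras have factor representations of types II and III.
\end{Remark}

\subsection{Hyperbolic groups}
The following example will not be used in the sequel. It shows that the phenomenon already occurs for some of the most familiar non-nuclear C*-algebras.

\begin{Example}
Let $\Gamma$ be a nontrivial hyperbolic group with infinite conjugacy classes, let $A=C^*_r(\Gamma)$ and let $M=L(\Gamma)$. Then $A$ is exact and has the Akemann--Ostrand property (see \cite[Section 5.3]{BO}). By \cite{Oz08} the group $\Gamma$ is weakly amenable. Hence there are finitely supported Fourier multipliers $M\to A$, with uniformly bounded completely bounded norms, which converge to the identity pointwise on $A$. A cluster point of these maps extends to a completely bounded projection of $M^{**}$ onto $A^{**}$. By a theorem of Haagerup and Pisier (see \cite[Chapters 22 and 23]{Pi}), a von Neumann subalgebra which is the range of a completely bounded projection is the range of a conditional expectation. Thus $(A,M)$ is admissible. We conclude that every unitary representation of $\Gamma$ which is weakly contained in the regular representation, and disjoint from it, is injective. In particular $\Sigma(C^*_r(\Gamma))=\{\II_1\}$.
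\end{Example}

\subsection{An example of type III$_0$}
Fix $\lambda\in(0,1)$, let $A=A_\lambda$ and let $M=A''$. The modular group of the vacuum state has period $2\pi/|\log\lambda|$. Hence it defines an action $\gamma$ of $\T$ on $M$, which restricts to a continuous action on $A$. By the discrete decomposition of III$_\lambda$ factors \cite{Co73}, $\widehat M=M\rtimes_\gamma\T$ is a II$_\infty$ factor, and the generator of the dual action scales its trace by $\lambda^{\pm1}$. It is not injective, since $\widehat M\rtimes\Z\cong M\vt\CB(\ell^2)$.

Let $g$ be an irrational rotation of $X=\R/\Z$. Let $D=C(X)\rtimes_g\Z$, with canonical unitary $v$ and dual action $\beta$ of $\T$.

\begin{Proposition}\label{prop:twisted}
The C*-algebra $B_0=(A\otimes D)\rtimes_{\gamma\otimes\beta}\T$ satisfies $\Sigma(B_0)=\{\II_\infty,\III_0\}$.
\end{Proposition}
\begin{proof}
For a quasi-invariant probability measure $\nu$ on $X$, let
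\[
N_\nu=\bigl(M\vt(L^\infty(X,\nu)\rtimes\Z)\bigr)\rtimes_{\gamma\otimes\beta}\T .
\]
This algebra is generated by a representation of $B_0$. It is also generated by the subalgebra $\widehat M\vt L^\infty(X,\nu)$ together with $v$. Averaging over $\beta$ gives a faithful normal conditional expectation onto this subalgebra which annihilates $v^k$ for $k\ne0$. Hence
\[
N_\nu=(\widehat M\vt L^\infty(X,\nu))\rtimes\Z,
\]
where $v$ acts by a generator of the dual action on $\widehat M$ and by $g$ on $X$. In particular $N_\nu$ is properly infinite and not injective. Since $g$ is free, the center of $N_\nu$ consists of the $g$-invariant functions.

We claim that every non-injective factor $N$ generated by a covariant representation $(\pi,U)$ is isomorphic to $N_\nu$ for some ergodic $\nu$. Let $N_1=\pi(A\otimes D)''$. Since $M$ is a factor, Theorem~\ref{thm:bidual} gives a central projection $e\in N_1$ such that $(1-e)N_1$ is injective and $eN_1=M\vt Q$, where $Q=e\pi(D)''$. The algebra $M\vt Q$ has no nonzero injective summand. Therefore $e$ is fixed by $\Ad U$, so it is central in $N$. If $e=0$, then $N$ is injective, because $\T$ is amenable. Hence $e=1$.

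Now $\Ad U$ extends $\beta$ to $Q$. Its fixed point algebra is $\pi(C(X))''=L^\infty(X,\nu)$ for some quasi-invariant $\nu$, and by averaging as before we see that $Q=L^\infty(X,\nu)\rtimes\Z$. Since $\T$ is compact, $(\pi,U)$ is contained in the associated regular covariant representation. So $N$ is a direct summand of $N_1\rtimes\T=N_\nu$. The claim follows by restricting $\nu$ to an invariant set.

It remains to find the type of $N_\nu$ for ergodic $\nu$. Let $h_k=d(\nu\circ g^k)/d\nu$. By the usual description of the core of a crossed product (see \cite[Chapter XII]{Ta}), the flow of weights of $N_\nu$ is the translation action of $\R$ on the algebra of $S$-invariant functions in $L^\infty(X\times\R)$, where
\[
S^k(x,s)=\bigl(g^kx,\ s+ka+\log h_k(x)\bigr),\qquad k\in\Z,
\]
and $a=\pm\log\lambda$.

Let $n\ge1$, and consider the integers $k$ with $ka<0$. If $(x,s)$ and $S^k(x,s)$ both lie in $X\times[-n,n]$, then $h_k(x)\ge e^{|ka|-2n}$. Since $\int h_k\,d\nu=1$, the set of such $x$ has measure at most $e^{2n-|ka|}$. By the Borel--Cantelli lemma, almost every point of $X\times[-n,n]$ returns to this set for only finitely many such $k$. It follows from the recurrence theorem that the conservative part of $S$ is null, so $S$ has a measurable fundamental domain. Thus countably many invariant functions separate the orbits in a conull set. If translation by $s_0$ fixed all invariant functions, then $(x,s+s_0)$ would lie in the orbit of $(x,s)$ for almost every $(x,s)$. As $g$ is free, this forces $s_0=0$. Hence the flow of weights is faithful, and $N_\nu$ is of type II$_\infty$ or III$_0$.

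Both cases occur. If $\nu$ is carried by one orbit, then $N_\nu\cong\widehat M\vt\CB(\ell^2)$. If $\nu$ is Lebesgue measure, then the flow of weights is the suspension of $g$, which is properly ergodic, and $N_\nu$ is of type III$_0$.
\end{proof}

\subsection{Detecting nuclearity}
We can now prove the results announced in the introduction.

\begin{Theorem}\label{thm:test}
Let $\Sigma\subseteq\CT$.
\begin{enumerate}
\item $\Sigma$ detects nuclearity if and only if it contains $\II_1$, $\II_\infty$ and $\III_\lambda$ for every $\lambda\in(0,1]$.
\item Suppose that $\Sigma$ is countable. Then $\Sigma=\Sigma(B)$ for some separable C*-algebra $B$ if and only if $\III_0\notin\Sigma$ or $\II_\infty\in\Sigma$.
\end{enumerate}
\end{Theorem}
\begin{proof}
(1) By Theorem~\ref{thm:single}, each of the listed types is the only element of $\Sigma(B)$ for some $B$. Hence it belongs to every set which detects nuclearity. Conversely, if $B$ is not nuclear then $\Sigma(B)\ne\varnothing$, and by Proposition~\ref{prop:III0} we have $\Sigma(B)\ne\{\III_0\}$. So $\Sigma(B)$ contains one of the listed types.

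(2) The condition is necessary by Proposition~\ref{prop:III0}. Suppose that it holds. By Theorem~\ref{thm:single} and Proposition~\ref{prop:twisted}, we can write $\Sigma=\bigcup_n\Sigma(B_n)$ for countably many separable algebras $B_n$ (if $\Sigma$ is empty, we take the single algebra $\C$). A factor representation of the $c_0$-direct sum $B=\bigoplus_nB_n$ vanishes on all but one of the summands. Therefore $\Sigma(B)=\Sigma$.
\end{proof}

\begin{Remark}
Part (1) holds for arbitrary sets of types. We do not know which uncountable sets are of the form $\Sigma(B)$.
\end{Remark}

\end{document}
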